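\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arccot}{arccot}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[Vortex sheets stretched by shear]{Global stability and scattering theory for vortex sheets stretched by shear: the sharp radius of analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A {\it helical sheet} is a straight vortex sheet on the cylinder $(\R/2\pi\Z)\times\R$ which is wound up by its own velocity field, by a Couette flow, or by both. We study its stability for the Birkhoff--Rott equation, which is ill-posed in Sobolev spaces. For an explicit number $\sigma_*$ we prove the following. (i) Every small perturbation of the shape and of the strength which is analytic in a strip of half-width $\sigma>\sigma_*$ gives a global analytic solution. The sheet winds up forever, its particles scatter, and the velocity converges to a shear flow. (ii) For every $\sigma<\sigma_*$ there are arbitrarily small perturbations, analytic in that strip, whose curvature blows up in finite time. The proofs rest on a {\it scaled Birkhoff--Rott equation}, in which the Kelvin--Helmholtz instability carries an integrable time factor, and on an analytic norm adapted to the resonances between different turns of the sheet.
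\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the long time behavior of vortex sheets in a two-dimensional ideal fluid which is $2\pi$-periodic in the horizontal variable $x$. The sheet is a curve $z(t,\alpha)=x(t,\alpha)+iy(t,\alpha)$, $\alpha\in\R$, and it moves by the Birkhoff--Rott equation
\begin{equation}\label{BR}
\pa_t\bar z(\alpha)=\beta y(\alpha)+\Gamma(\alpha)+\mathrm{p.v.}\int_\R\Big[\frac i2\cot\frac{z(\alpha)-z(\alpha')}2-\frac12\sgn(\alpha-\alpha')\Big]\Gamma'(\alpha')\,d\alpha'.
\end{equation}
The vorticity is the constant $-\beta$ plus the measure $-2\pi\,d\Gamma$ carried by the curve. The function $\Gamma$ does not depend on time. The case $\beta=0$ is the classical one, in which the flow is irrotational away from the sheet.

\subsection{Basic assumptions on the sheet}
We begin with two explanations.

\noindent(1). If $d\Gamma$ is a finite measure and $\Gamma(\alpha)=\frac12\int\sgn(\alpha-\alpha')d\Gamma(\alpha')$, the two terms without the cotangent cancel and \eqref{BR} is the usual periodic equation. The form \eqref{BR} also makes sense for infinite total circulation, because the bracket decays exponentially when $y$ increases linearly with $\alpha$.

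\noindent(2). Away from the sheet, the velocity $(\mathsf u^1,\mathsf u^2)$ at $z=x+iy$ is
\begin{equation}\label{field}
\mathsf u^1-i\mathsf u^2=\beta y+\Gamma(\alpha_0)+\int_\R\Big[\frac i2\cot\frac{z-z(\alpha')}2-\frac12\sgn(\alpha_0-\alpha')\Big]\Gamma'(\alpha')\,d\alpha',
\end{equation}
which does not depend on $\alpha_0$. Equation \eqref{BR} says that the sheet moves with the mean of the two traces of this field. This is the classical form of the Euler equations for a sheet (see \cite{Sa}).

Let $\Xi$ be either $\R$ with Lebesgue measure (decaying perturbations) or a lattice $\ell\Z$ with counting measure (periodic perturbations). For $\sigma\ge0$, let $\cA_\sigma$ be the algebra of real functions
\[
f(v)=\int_\Xi\hat f(\eta)e^{i\eta v}d\eta\quad\text{with}\quad\|f\|_{\cA_\sigma}:=\int_\Xi e^{\sigma|\eta|}|\hat f(\eta)|d\eta<\infty .
\]
We fix a mean strength $\gamma\in\R$ and assume:
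\begin{itemize}
\item[$\mathbf{(A1)}$] $\beta+\gamma=1$. Any nonzero total shear can be given this value by a change of time unit and a reflection.
\item[$\mathbf{(A2)}$] The initial time is $t_0>0$, and $z(t_0,\alpha)=t_0\alpha+iY_0(\alpha)$.
\item[$\mathbf{(A3)}$] The three components of
\[
G_0=(\omega_0,W_0,g_0):=\big(\Gamma'-\gamma,\ t_0(\beta Y_0+\Gamma-\alpha),\ Y_0'-1\big)
\]
belong to $\cA_\sigma$ for some $\sigma>0$.
\end{itemize}
For instance, $\mathbf{(A3)}$ holds when $Y_0-\alpha$ and $\Gamma-\gamma\alpha$ are any two functions in $\cA_{\sigma'}$ with $\sigma'>\sigma$. Thus the shape and the strength may be perturbed independently.

\subsection{Helical sheets and the Kelvin--Helmholtz instability}

\begin{definition}
The {\bf helical sheet} of strength $\gamma$ is
\[
z(t,\alpha)=(t+i)\alpha,\qquad\Gamma(\alpha)=\gamma\alpha .
\]
\end{definition}

It solves \eqref{BR} by $\mathbf{(A1)}$, since the bracket is then odd in $\alpha-\alpha'$. It corresponds to $G_0=0$.

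\begin{remark}
For $(\beta,\gamma)=(0,1)$ we have a periodic array of parallel sheets, sheared by their own field. This is a local model for the inner turns of a rolled-up spiral. For $(\beta,\gamma)=(1,0)$ the perturbed solutions are weak sheets, possibly of finite total circulation, which cross the Couette flow.
\end{remark}

\begin{remark}
The length element of the helical sheet is $(1+t^2)^{1/2}d\alpha$, and the velocity jumps across it by $2\pi|\gamma|(1+t^2)^{-1/2}$. A short wave $e^{i\eta\alpha}$ therefore has the Kelvin--Helmholtz growth rate $\pi|\gamma||\eta|/(1+t^2)$. The integral of this rate over $[t_0,\infty)$ is $\sigma_*|\eta|$, where
\begin{equation}\label{sigma*}
\sigma_*:=\pi|\gamma|\arccot t_0 .
\end{equation}
Note that $\arccot t_0$ is the initial angle between the sheet and the horizontal direction.
\end{remark}

\subsection{Problem, difficulty and strategy}

\subsubsection{Main problems and short review}
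We address two questions.
\smallskip

(Q1). Can stretching suppress the Kelvin--Helmholtz instability for all time, so that the Birkhoff--Rott equation has an {\it open} set of global analytic solutions? If so, how do they behave as $t\to\infty$?
\smallskip

(Q2). How much analyticity is needed?
\smallskip

The earlier results that bear on them are the following.

\noindent$\bullet$ Local existence for analytic sheets is due to Sulem, Sulem, Bardos and Frisch \cite{SSBF}. Near a flat sheet, Moore \cite{Mo79} predicted a curvature singularity in finite time, and Caflisch and Orellana \cite{CO1} proved existence for a long but finite time. Singular solutions were constructed in \cite{DR,CO2}. Lebeau \cite{Le} and Wu \cite{Wu} showed that a sheet with mild regularity and nonvanishing strength is automatically analytic. Global weak solutions exist when the singular part of the vorticity has a sign \cite{De}, but they are not known to remain sheets.

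\noindent$\bullet$ The closest global result is that of Duchon and Robert \cite{DR}; see also \cite{CO2}. They construct global solutions near a flat sheet. These lie on a stable manifold: the initial shape determines the initial strength. There are also exact self-similar solutions, namely logarithmic spirals \cite{CKO1}, of which symmetric ones are linearly unstable \cite{CKO2}, and algebraic spirals \cite{SWZ}. Global stability is known when a magnetic field makes the problem well-posed; see the work of Cai and Lei reviewed in \cite{Cai}.

\noindent$\bullet$ The stabilizing effect of stretching was found by Moore and Griffith-Jones \cite{MG} and by Moore \cite{Mo76}, through linear and asymptotic analysis. We are not aware of a nonlinear theorem that confirms it for all time.

\noindent$\bullet$ Bedrossian and Masmoudi \cite{BM} proved nonlinear inviscid damping near the Couette flow for vorticity in a Gevrey class. Point vortices and monotone shear flows are treated in \cite{IJ1,IJ2,MZ}. In all these works the perturbation of the vorticity is Gevrey regular, and instability occurs in weaker Gevrey classes \cite{DM}. They do not apply to a perturbation which is a singular measure.

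\subsubsection{Difficulties and strategies}\label{strategy}
We follow the plan that He and Li \cite{HL} used for the Boltzmann equation near traveling Maxwellians. They first scale out the free motion, so that the interaction acquires an integrable time factor. They then propagate smoothness in a norm whose radius decreases by the integral of that factor. Here the plan takes three steps.
\smallskip

\underline{\it Step 1: Scaling of the horizontal variable.} Put $v:=x/t$ and write the sheet as a graph $z=tv+iY(t,v)$. Regard $\Gamma$ as a function of $(t,v)$, and set $g:=Y_v-1$ and $\omega:=\Gamma_v-\gamma$. For $\operatorname{Im}\lambda>0$ let
\begin{equation}\label{kernel}
\mathsf K(s;\lambda):=\frac i2\cot\frac{s\lambda}2-\frac12\sgn s=\sgn s\sum_{k\ge1}e^{ik|s|\lambda}.
\end{equation}
The integral in \eqref{BR} is $u_+$ and its complex conjugate is $u_-$, where
\begin{equation}\label{upm}
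u_\pm(t,v)=u^x\mp iu^y:=\mathrm{p.v.}\int_\R\mathsf K\Big(s;\pm t+i+i\int_0^1g(v-\theta s)d\theta\Big)\big(\gamma+\omega(v-s)\big)ds .
\end{equation}
The large part $ts$ of the phase is now exactly linear in $s$, whatever the perturbation.
\smallskip

\underline{\it Step 2: Removing the free drift.} Put $W:=t(\beta y+\Gamma)-x$. Along the particles, \eqref{BR} gives
\[
\dot y=u^y,\qquad\dot W=\beta tu^y-u^x,\qquad\dot v=t^{-2}W+t^{-1}u^x .
\]
We will show that $u^x=O(t^{-2})$ and $u^y=O(t^{-3})$. So the transport velocity $\dot v$ carries the integrable factor $t^{-2}$.
\smallskip

\underline{\it Step 3: Resonances between different turns.} A decreasing radius alone does not close the estimates. The Fourier transform of $\mathsf K$ has poles close to $\eta=kt$, $k\in\Z\setminus\{0\}$. At these critical times a wave on the sheet has the same phase on all the turns, and the equations have coefficients of order one. A radius of analyticity with integrable derivative cannot absorb them at the frequencies $|\eta|\sim t$. We therefore add a Fourier weight which decreases while $\eta$ crosses a resonance and recovers between two resonances. We also measure the unknowns in different strengths near a resonance. Both ideas come from the multipliers of \cite{BM}. Our weights are explicit, and they allow a proof by contraction.

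\subsubsection{Scaled Birkhoff--Rott equation}
\begin{definition}
The {\bf scaled Birkhoff--Rott equation} for $G=(\omega,W,g)$ is
\begin{equation}\label{SBR}
\left\{\begin{aligned}
\pa_t\omega&=-\pa_v\big((\gamma+\omega)V\big),\\
\pa_tW&=\beta tu^y-u^x-V\pa_vW,\\
\pa_tg&=\pa_v\big(u^y-(1+g)V\big),
\end{aligned}\right.\qquad V:=t^{-2}W+t^{-1}u^x,
\end{equation}
with $u^x,u^y$ given by \eqref{upm}. A solution is called {\it analytic} if $\inf_v(1+g)>0$ and, on each compact time interval, $G$ is continuous with values in $\cA_{\sigma'}$ for some $\sigma'>0$.
\end{definition}

We use \eqref{upm} through an expansion in difference quotients, as in \cite{DR}. For complex $\mu$ with $|\mu-1|\le\frac12$ put
\begin{equation}\label{M}
\lambda_\pm:=t\pm i\mu,\qquad M_\pm(\zeta,\mu):=-i\Big(\frac\pi{\lambda_\pm}\cot\frac{\pi\zeta}{\lambda_\pm}-\frac1\zeta\Big),\qquad M_{\pm,n}(\zeta):=\frac1{n!}\pa_\mu^nM_\pm(\zeta,1).
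\end{equation}
These functions vanish at $\zeta=0$.

\begin{proposition}\label{expansion}
If $\omega,g\in\cA_0$ and $\|g\|_{\cA_0}<\frac12$, then $u_\pm=\sum_{n\ge0}\mathsf B_{\pm,n}(\gamma+\omega;g,\dots,g)$, where
\[
\mathsf B_{\pm,n}(f_0;f_1,\dots,f_n)(v):=\int_{\Xi^{n+1}}b_{\pm,n}(\eta_0,\dots,\eta_n)\prod_{j=0}^n\hat f_j(\eta_j)e^{i\eta_jv}d\eta_j,
\]
\[
b_{\pm,n}:=\int_{[0,1]^n}M_{\pm,n}\Big(\eta_0+\sum_{j=1}^n\theta_j\eta_j\Big)d\theta .
\]
The constant $\gamma$ stands for a point mass at $\eta_0=0$. Moreover
\begin{equation}\label{homog}
\pa_\mu M_\pm=\mp i\,\pa_\zeta\big(\zeta M_\pm/\lambda_\pm\big).
\end{equation}
\end{proposition}

The proof is given in the Appendix.

\subsection{Notations and main results}

\subsubsection{Notations}
\noindent$\bullet$ We put $\lr\eta:=1+|\eta|$, so that $\lr{\eta+\eta'}\le\lr\eta\lr{\eta'}$.

\noindent$\bullet$ $a\lesssim b$ means $a\le Cb$, and $a\sim b$ means $a\lesssim b\lesssim a$. Constants may depend on $t_0,\gamma,\sigma$. They never depend on $t$, on the frequencies, on $n$ or on the solution.

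\noindent$\bullet$ A positive function $\phi(t,\eta)$ is {\it temperate of order $k$} if $\phi(t,\eta)\lesssim\lr{\eta-\eta'}^k\phi(t,\eta')$ for all $t\ge t_0$ and $\eta,\eta'\in\R$. Then $1/\phi$ has order $k$ too, and orders add under products.

\subsubsection{Main results}
We first state the result for the scaled equation.

\begin{theorem}[Scaled Birkhoff--Rott equation]\label{T1}
Let $t_0>0$, $\gamma\in\R$, $\beta=1-\gamma$, and let $\sigma_*$ be given by \eqref{sigma*}.

\underline{(i). (Global well-posedness and scattering theory)} Let $\sigma>\sigma_*$ and $\kappa:=(\sigma-\sigma_*)/3$. There is $\delta_0>0$ such that, if $\delta:=\|G_0\|_{\cA_\sigma}\le\delta_0$, then \eqref{SBR} has a unique analytic solution on $[t_0,\infty)$ with $G(t_0)=G_0$. There is $G_\infty\in\cA_\kappa$ such that for all $t\ge t_0$
\begin{equation}\label{decay}
\|G\|_{\cA_\kappa}+t\|G-G_\infty\|_{\cA_\kappa}+t^2\|(u^x,V)\|_{\cA_\kappa}+t^3\|u^y\|_{\cA_\kappa}\lesssim\delta .
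\end{equation}

\underline{(ii). (Formation of singularities)} Let $0<\sigma<\sigma_*$. There are $T\in(t_0,\infty)$ and $\delta_1>0$ with the following property. For each $f\in\cA_0$ with $\|f\|_{\cA_0}\le\delta_1$ there is an analytic solution of \eqref{SBR} on $[t_0,T)$ which belongs to $C([t_0,T];\cA_0)$ and satisfies
\[
\|G(t_0)\|_{\cA_\sigma}\lesssim\|f\|_{\cA_0},\qquad\pa_vW(t_0)=t_0(\beta g+\omega)(t_0),
\]
and for which $g(T)-f$ has compactly supported Fourier transform.
\end{theorem}

For the original equation this gives the following.

\begin{theorem}[Birkhoff--Rott equation]\label{T2}
Assume $\mathbf{(A1)}$--$\mathbf{(A3)}$.

\underline{(i). (Stability, scattering and inviscid damping)} Let $\sigma>\sigma_*$. If $\delta:=\|G_0\|_{\cA_\sigma}$ is small enough, then \eqref{BR} has a solution on $[t_0,\infty)$. At each time the sheet is an analytic graph $y=Y(t,x/t)$ with $|Y_v-1|+|\Gamma_v-\gamma|\lesssim\delta$. There are functions $x_\infty,y_\infty$, with $y_\infty$ a bi-Lipschitz bijection of $\R$, such that uniformly in $\alpha$
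\begin{equation}\label{scatter}
x(t,\alpha)=t\big(\beta y_\infty+\Gamma\big)(\alpha)+x_\infty(\alpha)+O(\delta t^{-1}),\qquad y(t,\alpha)=y_\infty(\alpha)+O(\delta t^{-2}).
\end{equation}
With $U_\infty(y):=\beta y+\Gamma(y_\infty^{-1}(y))$, the velocity \eqref{field} satisfies, uniformly away from the sheet,
\begin{equation}\label{damping}
|\mathsf u^1(t,x,y)-U_\infty(y)|\lesssim(|\gamma|+\delta)\,t^{-1},\qquad|\mathsf u^2(t,x,y)|\lesssim(|\gamma|+\delta)\,t^{-2}.
\end{equation}

\underline{(ii). (The radius $\sigma_*$ is sharp)} Let $0<\sigma<\sigma_*$. There is $T<\infty$, and there are data with $\|G_0\|_{\cA_\sigma}$ arbitrarily small, such that the solution of \eqref{BR} is analytic on $[t_0,T)$ and the supremum of its curvature tends to infinity as $t\uparrow T$.
\end{theorem}

\subsubsection{Comments on the theorems}

\underline{(1).} {\it Comment on the global existence.} Result $(i)$ answers (Q1). In contrast with \cite{DR,CO2}, no relation between shape and strength is imposed. The mean strength need not be small, and the case $\beta=0$ is included. To our knowledge this is the first open set of global classical solutions of the Birkhoff--Rott equation.
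\smallskip

\underline{(2).} {\it Comment on the threshold.} Results $(i)$ and $(ii)$ answer (Q2). The threshold is exactly the total Kelvin--Helmholtz growth. The infinitely many resonances cost no further width, and neither do the nonlinear terms. When $\gamma=0$, every positive radius is enough.
\smallskip

\underline{(3).} {\it Comment on the damping.} The rates in \eqref{damping} are those of \cite{BM}. Here they hold in the supremum norm, although the velocity is discontinuous at all times.
\smallskip

\underline{(4).} {\it Comment on what is not proved.} We do not decide the case $\sigma=\sigma_*>0$. Uniqueness is proved only among analytic solutions of \eqref{SBR}. The flows approach a shear at infinity and so have infinite energy. The stability of spirals in the plane is not treated.

\section{Proof of Theorem \ref{T1}: global well-posedness and the scattering theory}

\subsection{Reformulation of equation \eqref{SBR}}
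In Proposition \ref{expansion} the constant term $\mathsf B_{\pm,0}(\gamma)$ vanishes. By \eqref{homog}, the part of $u_\pm$ which is linear in $G$ is
\begin{equation}\label{uL}
\hat u_{\pm,L}=M_\pm(\eta,1)P_\pm,\qquad P_\pm:=\hat\omega\mp\frac{i\gamma}{t\pm i}\,\hat g .
\end{equation}
Write $u^x=u^x_L+u^x_N$, $u^y=u^y_L+u^y_N$ and $V_L:=t^{-2}W+t^{-1}u_L^x$. Then \eqref{SBR} becomes
\begin{equation}\label{LN}
\pa_t\hat G=\mathsf L(t,\eta)\hat G+\widehat{\mathsf N(G)},
\end{equation}
where
\begin{align*}
\mathsf L\hat G&:=\big(-i\eta\gamma\hat V_L,\ \ \beta t\hat u^y_L-\hat u^x_L,\ \ i\eta(\hat u^y_L-\hat V_L)\big),\\
\mathsf N(G)&:=\big(-\pa_v(\gamma t^{-1}u_N^x+V\omega),\ \ \beta tu^y_N-u^x_N-V\pa_vW,\ \ \pa_v(u^y_N-t^{-1}u^x_N-Vg)\big).
\end{align*}

Put $\xi:=\max\{|\eta|/t,\frac12\}$. Our two basic weights are
\[
D(t,\eta):=\Big(\frac{\eta^2}{t^4}+\sin^2\pi\xi\Big)^{1/2},\qquad\Lambda(t,\eta):=-\cos(\pi\xi)\,\arsinh\Big(\frac{t\sin\pi\xi}{\xi}\Big).
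\]
The function $D$ is small only near a resonance. The function $\Lambda$ increases while a resonance is crossed, and vanishes for $|\eta|\le t/2$. We also set
\[
\rho:=\frac{\lr\eta}{t^2}\Big(1+\frac1D\Big),\qquad m:=\min\Big\{\frac1t,\frac{\lr\eta}{t^2}\Big\}\Big(1+\frac1D\Big),\qquad H:=1+\frac{\lr\eta}{tD}.
\]
The next two lemmas are elementary. They are proved in the Appendix.

\begin{lemma}\label{weights}
For $t\ge t_0$ the following hold.

(a). $D$ is temperate of order $1$; $\rho,m,H$ are temperate of order $2$; $e^\Lambda$ is temperate of order $6$. Also $D(t,0)=1$, $\Lambda(t,0)=0$, $|\Lambda|\le\log(1+4t)$, and
\[
t^{-1}+|\eta|t^{-2}\lesssim D\le1+|\eta|t^{-2}.
\]

(b). $H\lesssim t$, \ $m\lesssim1$, \ $\lr\eta m/t\le\rho$, \ and $mH\lesssim\rho/D$.

(c). $|\pa_t\log D|+|\pa_t\log H|\lesssim\rho$.

(d). If $|\eta|>t/2$, then $\pa_t\Lambda\ge\dfrac{\pi|\eta|}{t^2D}-\dfrac{|\eta|}{t^2}\big(8+\pi\log(1+4t)\big)$.
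\end{lemma}

\begin{lemma}\label{symbols}
For $t\ge t_0$, $\zeta\in\R$ and $|\mu-1|\le\frac12$,
\[
|M_\pm(\zeta,\mu)|\lesssim m(t,\zeta),\qquad|M_+(\zeta,\mu)-M_-(\zeta,\mu)|\lesssim\frac{\rho}{tD}(t,\zeta).
\]
\end{lemma}

By Cauchy's estimate, $M_{\pm,n}$ and $M_{+,n}-M_{-,n}$ obey the same bounds with an extra factor $2^n$. In particular $|b_{\pm,n}|\lesssim2^n$.

\subsection{Estimate of the linear part}
For a vector $\hat G=(\hat\omega,\hat W,\hat g)\in\mathbb C^3$ at frequency $\eta$, put
\[
|\hat G|_t:=\big(|\hat\omega|^2+D^2|\hat W|^2+H^{-2}|\hat g|^2\big)^{1/2},\qquad|\hat G|_\circ:=|\hat\omega|+\lr\eta|\hat W|+|\hat g| .
\]
On a bounded time interval we have $D\sim\rho\sim\lr\eta$ and $H\sim1$, so that $|\hat G|_t\sim|\hat G|_\circ$.

\begin{lemma}\label{crude}
We have $|\mathsf L\hat G|_t\lesssim\rho|\hat G|_t$. There is $C_*=C_*(t_0,\gamma)$ such that every solution of $\pa_t\hat G=\mathsf L\hat G$ satisfies $\frac d{dt}|\hat G|_t\le C_*\rho|\hat G|_t$.
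\end{lemma}

\begin{proof}
By \eqref{uL}, Lemma \ref{symbols} and Lemma \ref{weights}(b),
\begin{gather*}
|\hat u^x_L|\lesssim m\Big(|\hat\omega|+\frac{|\hat g|}t\Big)\lesssim m|\hat G|_t,\qquad|\hat u^y_L|\lesssim\frac\rho{tD}|\hat\omega|+\frac mt|\hat g|\lesssim\frac\rho{tD}|\hat G|_t,\\
|\hat V_L|\lesssim\Big(\frac1{t^2D}+\frac mt\Big)|\hat G|_t\lesssim\frac\rho{\lr\eta}|\hat G|_t .
\end{gather*}
Since $m\lesssim\rho/D$ and $\lr\eta/(tD)\le H$, the three components of $\mathsf L\hat G$ are bounded by $\rho$, $\rho/D$ and $\rho H$ times $C|\hat G|_t$. This is the first claim. The second follows from it and Lemma \ref{weights}(c).
\end{proof}

On bounded time intervals we need the exact growth rate. Put
\[
a(t,\eta):=\frac{\pi\gamma|\eta|}{1+t^2},\qquad Z_\pm:=\hat\omega-\frac{\gamma(1\pm t)}{1+t^2}\,\hat g=\frac{P_+\pm iP_-}{1\pm i}.
\]

\begin{lemma}\label{KH}
Let $t\in[t_0,T]$, $|\eta|\ge1$ and $\pa_t\hat G=\mathsf L\hat G+\hat F$. Then, with constants depending on $T$,
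\[
|\pa_tZ_\pm\mp aZ_\pm|\lesssim|\hat G|_\circ+|\hat F|_\circ,\qquad|\pa_t\hat g|+|\eta\,\pa_t\hat W|\lesssim|\eta|(|Z_+|+|Z_-|)+|\hat G|_\circ+|\hat F|_\circ .
\]
\end{lemma}

\begin{proof}
The second bound follows from $|\hat u_{\pm,L}|\lesssim|P_\pm|\lesssim|Z_+|+|Z_-|$. For the first, we compute modulo $O(|\hat G|_\circ+|\hat F|_\circ)$. We have $\pa_t\hat\omega\equiv-i\eta\gamma\hat u^x_L/t$ and $\pa_t\hat g\equiv i\eta(\hat u^y_L-\hat u^x_L/t)$. Hence
\[
\pa_tP_\pm\equiv-\frac{i\eta\gamma}{t\pm i}(\hat u^x_L\pm i\hat u^y_L)=-\frac{i\eta\gamma}{t\pm i}\,\hat u_{\mp,L}.
\]
By \eqref{M}, $M_\pm(\eta,1)=\pm\pi\sgn\eta/(t\pm i)+O(|\eta|^{-1})$. So $\pa_tP_\pm\equiv\pm iaP_\mp$, which is the same as $\pa_tZ_\pm\equiv\pm aZ_\pm$.
\end{proof}

We can now define the radius of analyticity and the main weight. With $K:=C_*+1$ and $N:=12K+12$, put
\begin{equation}\label{A}
r(t):=\kappa+\pi|\gamma|\arccot t+\kappa\Big(\frac{t_0}t\Big)^{1/2},\qquad A(t,\eta):=e^{r(t)|\eta|}\lr\eta^Ne^{-K\Lambda(t,\eta)}.
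\end{equation}
Thus $r(t_0)=\sigma-\kappa$ and $r(t)>\kappa$.

\begin{proposition}\label{linear}
There is $c>0$ such that every solution of $\pa_t\hat G=\mathsf L\hat G$ satisfies, for $t\ge t'\ge t_0$,
\[
A(t,\eta)|\hat G(t)|_t\lesssim\exp\Big(-c\int_{t'}^t\rho(\tau,\eta)d\tau\Big)A(t',\eta)|\hat G(t')|_{t'} .
\]
\end{proposition}

\begin{proof}
It is enough to prove the bound separately on $[t_1,\infty)$ and on $[t_0,t_1]$, for one number $t_1\ge\max\{2,t_0\}$.

\underline{\it Large times.} If $|\eta|<t/2$, then $\Lambda=0$ and $\rho\le2\lr\eta t^{-2}$. If $|\eta|>t/2\ge1$, then $\rho\le2|\eta|t^{-2}+2|\eta|/(t^2D)$, and we use Lemma \ref{weights}(d). In both cases
\[
\pa_t\log A+K\rho\le-\frac\kappa2t_0^{1/2}t^{-3/2}|\eta|+CK|\eta|t^{-2}\log(1+4t)+2Kt^{-2}.
\]
Choose $t_1$ so large that the sum of the first two terms is nonpositive for $t\ge t_1$. Then Lemma \ref{crude} gives
\[
\frac d{dt}\big(A|\hat G|_t\big)\le(-\rho+2Kt^{-2})A|\hat G|_t,
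\]
which proves the bound on $[t_1,\infty)$.

\underline{\it Bounded times.} On $[t_0,t_1]$ the function $\Lambda$ is bounded. For $|\eta|\le1$ the matrix $\mathsf L$ is bounded and the claim is clear. For $|\eta|\ge1$ and $0<\epsilon\le1$, put
\[
E^2:=|Z_+|^2+|Z_-|^2+\epsilon^2\big(|\hat g|^2+|\eta\hat W|^2\big).
\]
For fixed $\epsilon$ we have $E\sim|\hat G|_\circ$. By Lemma \ref{KH},
\[
E'\le\big(|a|+C\epsilon|\eta|+C_\epsilon\big)E,
\]
with $C$ independent of $\epsilon$. On the other hand $r'(t)|\eta|\le-|a|-2c_1|\eta|$, where $c_1:=\frac\kappa4t_0^{1/2}t_1^{-3/2}$. Take $\epsilon$ with $C\epsilon\le c_1$. Then
\[
(e^{r|\eta|}E)'\le(-c_1|\eta|+C_\epsilon)e^{r|\eta|}E .
\]
Since $\rho\sim\lr\eta$ on $[t_0,t_1]$, the bound follows.
\end{proof}

\subsection{Estimate of the velocity}
We work with functions whose Fourier transform is continuous in $t\in[t_0,\infty)$ for almost every $\eta$. As in \cite{DR}, the supremum in time is taken inside the frequency integral. For a weight $\phi$, put
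\[
\|f\|_\phi:=\int_\Xi\sup_{t\ge t_0}\frac{A|\hat f|}{\phi}\,d\eta,\qquad\|f\|_\flat:=\int_\Xi\sup_{t\ge t_0}e^{r(t)|\eta|}\lr\eta^{6K+8}|\hat f|\,d\eta .
\]
For solutions and for source terms we use
\begin{align*}
\tn G&:=\int_\Xi\sup_{t\ge t_0}A|\hat G|_t\,d\eta\ \sim\ \|\omega\|_1+\|W\|_{1/D}+\|g\|_H,\\
\tn F_\rho&:=\int_\Xi\sup_{t\ge t_0}\frac A\rho|\hat F|_t\,d\eta\ \sim\ \|F_1\|_\rho+\|F_2\|_{\rho/D}+\|F_3\|_{\rho H}.
\end{align*}
Here $\|\cdot\|_1$ is the norm with weight $\phi=1$.

By Lemma \ref{weights}(a), $A\gtrsim e^{r|\eta|}\lr\eta^{6K+12}$. Therefore
\begin{equation}\label{low}
\|f\|_\flat\lesssim\|f\|_\phi\qquad\text{whenever }\phi\lesssim\lr\eta^4 .
\end{equation}
Since $1/D\lesssim\lr\eta$ and $H\lesssim\lr\eta$, this applies to $\omega$, $g$, $W$ and $\pa_vW$.

Next, let $\eta=\eta_0+\dots+\eta_n$, and let $\eta_l$ have the largest modulus among the $\eta_j$. Then $\lr\eta\le(n+1)\lr{\eta_l}$ and $\lr{\eta-\eta_l}\le\prod_{j\ne l}\lr{\eta_j}$. So for $\phi$ temperate of order $4$,
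\begin{equation}\label{key}
\frac A\phi(t,\eta)\lesssim(n+1)^N\,\frac A\phi(t,\eta_l)\prod_{j\ne l}e^{r(t)|\eta_j|}\lr{\eta_j}^{6K+4}.
\end{equation}

\begin{lemma}\label{velocity}
There is $\epsilon_0>0$ such that, if $\tn G,\tn{\tilde G}\le\epsilon\le\epsilon_0$, then
\[
\|u^x_N(G)-u^x_N(\tilde G)\|_m+\|u^y_N(G)-u^y_N(\tilde G)\|_{\rho/(tD)}\lesssim\epsilon\,\tn{G-\tilde G}.
\]
\end{lemma}

\begin{proof}
The symbols of order $n$ in $u^x$ and $u^y$ are
\[
b_n^x:=\tfrac12(b_{+,n}+b_{-,n}),\qquad b_n^y:=\tfrac1{2i}(b_{-,n}-b_{+,n}).
\]
Let $n\ge1$. We split $\Xi^{n+1}$ according to the index $l$ of the largest frequency, choosing $l\ge1$ in case of a tie.

\noindent$\bullet$ {\it Case 1: $l=0$.} The argument of $M_{\pm,n}$ differs from $\eta_0$ by at most $\sum_{j\ge1}|\eta_j|$. By Lemma \ref{symbols} and Lemma \ref{weights}(a),
\begin{equation}\label{case1}
|b^x_n|\lesssim2^nm(t,\eta_0)\prod_{j\ge1}\lr{\eta_j}^2,\qquad|b^y_n|\lesssim2^n\frac\rho{tD}(t,\eta_0)\prod_{j\ge1}\lr{\eta_j}^3 .
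\end{equation}

\noindent$\bullet$ {\it Case 2: $l\ge1$.} By symmetry let $l=1$. If $\eta_1=0$, all frequencies vanish and so does the symbol. Otherwise we integrate exactly in $\theta_1$. By \eqref{homog}, $M_{\pm,n}=\pa_\zeta R_{\pm,n}$ with
\[
R_{\pm,n}(\zeta):=\mp\frac i{n!}\pa_\mu^{n-1}\Big(\frac{\zeta M_\pm}{\lambda_\pm}\Big)\Big|_{\mu=1},\qquad|R_{\pm,n}(\zeta)|\lesssim2^n\frac{|\zeta|}t\,m(t,\zeta).
\]
Put $\zeta_0:=\eta_0+\sum_{j\ge2}\theta_j\eta_j$, so that $|\zeta_0|\le n|\eta_1|$. Then
\[
\Big|\int_0^1M_{\pm,n}(\zeta_0+\theta_1\eta_1)d\theta_1\Big|=\frac{|R_{\pm,n}(\zeta_0+\eta_1)-R_{\pm,n}(\zeta_0)|}{|\eta_1|}\lesssim\frac{(n+1)2^n}t\big(m(t,\zeta_0+\eta_1)+m(t,\zeta_0)\big).
\]
Both values of $m$ are $\lesssim\lr{\zeta_0}^2m(t,\eta_1)$. For the second one we use $m(t,\zeta_0)\lesssim\lr{\zeta_0}^2m(t,0)$ and $m(t,0)\le2m(t,\eta_1)$. Therefore
\begin{equation}\label{case2}
|b^x_n|+|b^y_n|\lesssim(n+1)2^n\,\frac{m(t,\eta_1)}t\prod_{j\ne1}\lr{\eta_j}^2 .
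\end{equation}
The large frequency is here carried by a factor measured with the weight $H$. By Lemma \ref{weights}(b), $mH/t\lesssim m$ and $mH/t\lesssim\rho/(tD)$.

Now apply \eqref{key} with $\phi=m$ and with $\phi=\rho/(tD)$. The factor with the largest frequency is estimated in its own norm, and all the others in $\|\cdot\|_\flat$. By \eqref{case1}, \eqref{case2} and \eqref{low}, the multilinear operators $\mathsf B_n^x,\mathsf B_n^y$ with symbols $b^x_n,b^y_n$ satisfy
\[
\|\mathsf B^x_n(f_0;f_1,\dots,f_n)\|_m+\|\mathsf B^y_n(f_0;f_1,\dots,f_n)\|_{\rho/(tD)}\le C^{n+1}\|f_0\|_1\prod_{j=1}^n\|f_j\|_H .
\]
If $f_0$ is the constant $\gamma$, only Case 2 occurs, and the same bound holds with $|\gamma|$ in place of $\|f_0\|_1$.

The functions $u^x_N,u^y_N$ are the sums of the terms with $f_0=\omega$, $n\ge1$, and of the terms with $f_0=\gamma$, $n\ge2$. Each of these is at least quadratic in $G$. The lemma follows from multilinearity by summing a geometric series.
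\end{proof}

Together with the bounds for $u_L^x,u_L^y,V_L$ in the proof of Lemma \ref{crude}, this gives
\begin{equation}\label{uV}
\|u^x\|_m+\|u^y\|_{\rho/(tD)}+\|V\|_{\rho/\lr\eta}+\|t^2V\|_\flat\lesssim\tn G\qquad\text{if }\tn G\le\epsilon_0 .
\end{equation}
For the last term we used \eqref{low} and $t^2\rho/\lr\eta=1+1/D\lesssim\lr\eta$. The same bounds hold for differences, with $\tn{G-\tilde G}$ on the right.

\subsection{Estimate of the nonlinear part}

\begin{lemma}\label{nonlinear}
If $\tn G,\tn{\tilde G}\le\epsilon\le\epsilon_0$, then $\tn{\mathsf N(G)-\mathsf N(\tilde G)}_\rho\lesssim\epsilon\,\tn{G-\tilde G}$.
\end{lemma}

\begin{proof}
The terms of $\mathsf N$ in which $u^x_N$ and $u^y_N$ appear explicitly are controlled by Lemma \ref{velocity} and the inequalities
\[
\lr\eta\frac mt\le\rho\le\rho H,\qquad m\lesssim\frac\rho D,\qquad\lr\eta\frac\rho{tD}\le\rho H .
\]
For the transport terms we use \eqref{key} with $n=1$, splitting according to which factor has the larger frequency. For $\phi$ temperate of order $4$ this gives
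\[
\|Vf\|_\phi\lesssim\|V\|_\phi\|f\|_\flat+\|t^2V\|_\flat\|t^{-2}f\|_\phi .
\]
We apply it with
\[
(f,\phi)=\Big(\omega,\frac\rho{\lr\eta}\Big),\qquad\Big(\pa_vW,\frac\rho D\Big),\qquad\Big(g,\frac{\rho H}{\lr\eta}\Big).
\]
In each case $\phi\gtrsim\rho/\lr\eta$, because $D\lesssim\lr\eta$ and $H\ge1$. So the first product is controlled by \eqref{uV} and \eqref{low}. In each case we also have $\|t^{-2}f\|_\phi\lesssim\tn G$, because $t^{-2}\le\rho/\lr\eta$. Hence
\[
\|\pa_v(V\omega)\|_\rho+\|V\pa_vW\|_{\rho/D}+\|\pa_v(Vg)\|_{\rho H}\lesssim\tn G^2 .
\]
These expressions are bilinear in $V$ and $G$, so differences are estimated in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{T1}: result $(i)$}

\begin{proof}
\underline{\it Step 1: Existence.} Let $S(t,t';\eta)$ be the propagator of $\mathsf L$, and define
\[
\widehat{\Phi(G)}(t):=S(t,t_0)\hat G_0+\int_{t_0}^tS(t,t')\widehat{\mathsf N(G)}(t')\,dt'.
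\]
For each $\eta$ we have
\[
\int_{t_0}^t\rho(t',\eta)\exp\Big(-c\int_{t'}^t\rho\Big)dt'\le\frac1c .
\]
Also $A(t_0,\eta)|\hat G_0|_{t_0}\lesssim e^{\sigma|\eta|}|\hat G_0|$, because $r(t_0)<\sigma$. By Proposition \ref{linear} and Lemma \ref{nonlinear},
\[
\tn{\Phi(G)}\le C\delta+C\epsilon^2,\qquad\tn{\Phi(G)-\Phi(\tilde G)}\le C\epsilon\,\tn{G-\tilde G}
\]
on the ball of radius $\epsilon\le\epsilon_0$. The map $\Phi$ preserves real functions. For $\epsilon=2C\delta$ and $\delta$ small it is a contraction of this ball. Its fixed point solves \eqref{LN} and satisfies $\tn G\lesssim\delta$.

By \eqref{low} and dominated convergence, $G\in C([t_0,\infty);\cA_\kappa)$ with norm $\lesssim\delta$. So Proposition \ref{expansion} applies, and $G$ is an analytic solution of \eqref{SBR}.
\smallskip

\underline{\it Step 2: Scattering.} Since $1/D\lesssim\lr\eta$ and $H\lesssim\lr\eta$, we have
\[
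m+\rho+\frac\rho D+\rho H\lesssim\frac{\lr\eta^4}{t^2},\qquad\frac\rho{tD}\lesssim\frac{\lr\eta^4}{t^3}.
\]
The bounds for $u^x,u^y,V$ in \eqref{decay} now follow from \eqref{uV} and \eqref{low}. By Lemmas \ref{crude} and \ref{nonlinear}, $\tn{\pa_tG}_\rho\lesssim\delta$. Hence $\|\pa_tG\|_{\cA_\kappa}\lesssim\delta t^{-2}$, which gives $G_\infty$ and the remaining bound in \eqref{decay}.
\smallskip

\underline{\it Step 3: Uniqueness.} Let $\tilde G$ be another analytic solution with $\tilde G(t_2)=G(t_2)$ at some time $t_2$. Near $t_2$ both solutions are bounded in some $\cA_{\sigma'}$ with $0<\sigma'\le\kappa$. By continuity, $g$ and $\tilde g$ have norm at most $\frac14$ there.

Since $|b_{\pm,n}|\lesssim2^n$, the maps $G\mapsto u_\pm$ are Lipschitz on such a set in every $\cA_{\sigma''}$ with $\sigma''\le\sigma'$. Thus for $0\le\sigma_1<\sigma_2\le\sigma'$ and $t\ge t_2$ close to $t_2$,
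\[
\|(G-\tilde G)(t)\|_{\cA_{\sigma_1}}\le\frac C{\sigma_2-\sigma_1}\int_{t_2}^t\|(G-\tilde G)(t')\|_{\cA_{\sigma_2}}dt'.
\]
Iterating $n$ times, with equal steps between $0$ and $\sigma'$, gives
\[
\|(G-\tilde G)(t)\|_{\cA_0}\lesssim\frac1{n!}\Big(\frac{Cn(t-t_2)}{\sigma'}\Big)^n .
\]
This tends to zero when $t-t_2$ is small. The set of times at which $G=\tilde G$ is also closed, and uniqueness follows.
\end{proof}

\section{Proof of Theorem \ref{T1}: formation of singularities}

We adapt the constructions of \cite{DR,CO2}: the stable mode is prescribed at the initial time, and the shape at the final time. Since $0<\sigma<\sigma_*$, we have $\gamma\ne0$, and we can fix $T<\infty$ and $\nu\in(0,1)$ such that
\[
\nu\Theta(t_0)\ge\sigma,\qquad\text{where}\quad\Theta(t):=\int_t^T\frac{\pi|\gamma|}{1+\tau^2}d\tau .
\]
Constants in this section may depend on $T$ and $\nu$. For a function $h$ of time, at frequency $\eta$, put
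\[
[h]:=\sup_{t\in[t_0,T]}e^{\nu\Theta(t)|\eta|}|h(t)|,
\]
where $|\cdot|_\circ$ is used for vectors. Let $(Z_u,Z_s):=(Z_+,Z_-)$ if $\gamma>0$, and $(Z_u,Z_s):=(Z_-,Z_+)$ if $\gamma<0$.

\begin{lemma}\label{BVP}
There is $\eta_*\ge1$ with the following property. Given $\hat f\in\mathbb C$ and a continuous $\hat F$, consider $\pa_t\hat G=\mathsf L\hat G+\hat F$ on $[t_0,T]$ with the conditions
\begin{align*}
&\hat G(t_0)=0&&\text{if }|\eta|\le\eta_*,\\
&Z_s(t_0)=0,\quad i\eta\hat W(t_0)=t_0(\beta\hat g+\hat\omega)(t_0),\quad\hat g(T)=\hat f&&\text{if }|\eta|>\eta_* .
\end{align*}
This problem has a unique solution, and $[\hat G]\lesssim|\hat f|+\lr\eta^{-1}[\hat F]$.
\end{lemma}

\begin{proof}
Once $\eta_*$ is fixed, the case $|\eta|\le\eta_*$ follows from Gronwall's lemma. So let $|\eta|\ge1$, let $\hat G$ satisfy the second set of conditions, and put $B:=[\hat G]+[\hat F]$.

Note that $|a|=-\Theta'|\eta|\sim|\eta|$. We use Lemma \ref{KH}, integrating the equation for $Z_s$ forward and the equation for $Z_u$ backward. In the weighted norm, the two Duhamel kernels decay at the rates $(1+\nu)|a|$ and $(1-\nu)|a|$. Hence
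\[
[Z_s]\lesssim|\eta|^{-1}B,\qquad[Z_u]\lesssim|Z_u(T)|+|\eta|^{-1}B .
\]
Since $Z_--Z_+=2\gamma t\hat g/(1+t^2)$, we have $|Z_u(T)|\lesssim|Z_s(T)|+|\hat f|$. The same identity shows that $Z_\pm$ control $\hat g$ and $\hat\omega$. Thus
\[
[\hat\omega]+[\hat g]\lesssim[Z_+]+[Z_-]\lesssim|\hat f|+|\eta|^{-1}B .
\]
We integrate the equation for $\hat W$ forward, with a kernel decaying at the rate $\nu|a|$. With the condition on $\hat W(t_0)$ this gives
\[
[\eta\hat W]\lesssim[Z_+]+[Z_-]+|\eta|^{-1}B .
\]
So $[\hat G]\lesssim|\hat f|+|\eta|^{-1}([\hat G]+[\hat F])$. For $|\eta|>\eta_*$ large, the term $[\hat G]$ on the right is absorbed.

This proves the estimate and uniqueness. We have three linear conditions for a linear system in $\mathbb C^3$, so uniqueness implies existence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}: result $(ii)$]
Put $\|G\|_*:=\int_\Xi[\hat G]d\eta$. The scalar norm $\int_\Xi[\hat h]d\eta$ is an algebra norm, and $\|G\|_*$ controls $\omega,g,W,\pa_vW$ in it. Using $|b_{\pm,n}|\lesssim2^n$ and the formula for $\mathsf N$, we get
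\[
\int_\Xi\lr\eta^{-1}\big[\widehat{\mathsf N(G)}-\widehat{\mathsf N(\tilde G)}\big]d\eta\lesssim\epsilon\|G-\tilde G\|_*\qquad\text{if }\|G\|_*,\|\tilde G\|_*\le\epsilon\ll1 .
\]
Consider the map which sends $G$ to the solution given by Lemma \ref{BVP}, with $\hat F=\widehat{\mathsf N(G)}$ and $\hat f=\hat f(\eta)$. The system and the boundary conditions are invariant under $\hat G(\eta)\mapsto\overline{\hat G(-\eta)}$, so the map preserves real functions. If $\|f\|_{\cA_0}$ is small, it is a contraction of a ball of radius $C\|f\|_{\cA_0}$.

The fixed point solves \eqref{SBR}. It is analytic on $[t_0,T)$ because $\Theta>0$ there, and it lies in $C([t_0,T];\cA_0)$ by dominated convergence. Since $\nu\Theta(t_0)\ge\sigma$, we have $\|G(t_0)\|_{\cA_\sigma}\lesssim\|f\|_{\cA_0}$. The boundary conditions give $\pa_vW(t_0)=t_0(\beta g+\omega)(t_0)$, and $\hat g(T)=\hat f$ for $|\eta|>\eta_*$.
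\end{proof}

\section{Proof of Theorem \ref{T2}}

\begin{proof}
\underline{\it Step 1: Return to the Birkhoff--Rott equation.} Let $G$ be an analytic solution of \eqref{SBR} whose data come from $(Y_0,\Gamma)$ as in $\mathbf{(A3)}$. Let $v(t,\alpha)$ be the flow of $V$ with $v(t_0,\alpha)=\alpha$, and put
\[
x(t,\alpha):=tv(t,\alpha),\qquad y(t,\alpha):=Y_0(\alpha)+\int_{t_0}^tu^y(t',v(t',\alpha))dt'.
\]
The first and third equations in \eqref{SBR} give
\begin{equation}\label{jac}
(\gamma+\omega)\,\pa_\alpha v=\Gamma'(\alpha),\qquad(1+g)\,\pa_\alpha v=\pa_\alpha y .
\end{equation}
So the curve $z=x+iy$ is an analytic graph with $Y_v=1+g$. Changing variables from $\alpha'$ to $v'$, we see that the integral in \eqref{BR} equals $u_+(t,v(t,\alpha))$.

By the second equation in \eqref{SBR},
\[
\frac d{dt}\Big(v+\frac Wt-\beta y\Big)=V+\beta u^y-\frac{u^x}t-\frac W{t^2}-\beta u^y=0 .
\]
The value at $t_0$ is $\Gamma(\alpha)$. Hence $\pa_tx=v+tV=\beta y+\Gamma+u^x$. Since $\pa_ty=u^y$, the curve solves \eqref{BR}.
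\smallskip

\underline{\it Step 2: Scattering of the particles.} Let $G$ be given by Theorem \ref{T1}$(i)$. By \eqref{decay}, $|\pa_ty|\lesssim\delta t^{-3}$, so $y=y_\infty+O(\delta t^{-2})$. Then $\pa_tx=\beta y_\infty+\Gamma+O(\delta t^{-2})$, and \eqref{scatter} follows.

Since $|\pa_vV|\lesssim\delta t^{-2}$, we have $\pa_\alpha v=1+O(\delta)$. By \eqref{jac}, $\pa_\alpha y=1+O(\delta)$ uniformly in time. Hence $y_\infty$ is a bi-Lipschitz bijection.
\smallskip

\underline{\it Step 3: Inviscid damping.} Let $z=x+iy$ lie off the sheet. There is exactly one $\alpha_0$ with $y(t,\alpha_0)=y$, and we use it in \eqref{field}. Put $v_0:=v(t,\alpha_0)$ and
\[
\varphi(v):=z-tv-iY(t,v),\qquad e(v):=\exp\big(i\sgn(v_0-v)\varphi(v)\big),\qquad q:=\frac{\gamma+\omega}{t+iY_v}.
\]
The number $\varphi(v_0)$ is real, and by periodicity we may assume that it lies in $(0,2\pi)$. We have $|e(v)|\le e^{-|v-v_0|/2}$. For $v\ne v_0$, the integrand in \eqref{field} is
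\[
\sgn(v_0-v)\frac{e}{1-e}(\gamma+\omega)=-iq\,\pa_v\log(1-e).
\]
We integrate by parts on each side of $v_0$, using $\arg(1-e^{i\varphi})=(\varphi-\pi)/2$ for $\varphi\in(0,2\pi)$. This gives
\[
\mathsf u^1-i\mathsf u^2=\beta y+\Gamma(\alpha_0)+q(v_0)\big(\varphi(v_0)-\pi\big)-i\sum_{k\ge1}\frac1k\int_\R q_v\,e^k\,dv,
\]
where $e^k$ is the $k$-th power of the function $e(v)$.

By \eqref{decay}, $|q_v|+|q_{vv}|\lesssim\delta/t$. One more integration by parts bounds the $k$-th integral by $C\delta/(kt^2)$, so the series is $O(\delta t^{-2})$. Moreover
\[
|q|\lesssim(|\gamma|+\delta)t^{-1},\qquad|\operatorname{Im}q|\lesssim(|\gamma|+\delta)t^{-2},\qquad|\alpha_0-y_\infty^{-1}(y)|\lesssim\delta t^{-2}.
\]
This proves \eqref{damping} and completes result $(i)$.
\smallskip

\underline{\it Step 4: Blow-up of the curvature.} Apply Theorem \ref{T1}$(ii)$ with $\hat f(\eta)=\epsilon\lr\eta^{-3/2}$ and $\epsilon>0$ small. Define
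\[
Y_0(\alpha):=\alpha+\int_0^\alpha g(t_0,v)dv,\qquad\Gamma:=\alpha+\frac{W(t_0)}{t_0}-\beta Y_0 .
\]
Because $\pa_vW(t_0)=t_0(\beta g+\omega)(t_0)$, we have $\Gamma'=\gamma+\omega(t_0)$. So $G(t_0)$ has the form $\mathbf{(A3)}$, its norm in $\cA_\sigma$ is $O(\epsilon)$, and Step 1 applies on $[t_0,T)$.

The function $f$ is not Lipschitz, since
\[
f(0)-f(v)=\int_\Xi(1-\cos\eta v)\hat f(\eta)\,d\eta\gtrsim\epsilon|v|^{1/2}\qquad\text{for small }|v| .
\]
The function $g(T)-f$ is Lipschitz, so $g(T)$ is not. As $g(t)\to g(T)$ uniformly, we conclude that $\|\pa_vg(t)\|_{L^\infty}\to\infty$ as $t\uparrow T$. The curvature of the sheet is $t|\pa_vg|(t^2+(1+g)^2)^{-3/2}$, and result $(ii)$ follows.
\end{proof}

\section{Appendix}
We first prove Proposition \ref{expansion}, and then the two lemmas on the weights and the symbols.

\subsection{Proof of Proposition \ref{expansion}}
Let $\operatorname{Im}\lambda>0$. The kernel \eqref{kernel} is odd in $s$, so
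\[
\mathrm{p.v.}\int_\R\mathsf K(s;\lambda)e^{-is\zeta}ds=-2i\sum_{k\ge1}\int_0^\infty e^{ik\lambda s}\sin(s\zeta)ds=-i\sum_{k\ge1}\frac{2\zeta}{\zeta^2-k^2\lambda^2}=-i\Big(\frac\pi\lambda\cot\frac{\pi\zeta}\lambda-\frac1\zeta\Big).
\]
The right side is even in $\lambda$. For $\lambda=\pm t+i\mu$ it therefore equals $M_\pm(\zeta,\mu)$. It is also homogeneous of degree $-1$ in $(\zeta,\lambda)$, and Euler's identity gives \eqref{homog}.

Fix $t$, and let $\lambda=\pm t+i\mu$ with $|\mu-1|\le\frac12$. Uniformly in $\mu$, we have $\mathsf K=i/(\lambda s)+O(1)$ for $|s|\le1$ and $\mathsf K=O(e^{-|s|/2})$ for $|s|\ge1$. Thus the truncated integrals $\int_{|s|>\epsilon}\mathsf Ke^{-is\zeta}ds$ are holomorphic in $\mu$ and bounded uniformly in $\epsilon$ and $\zeta$. Their $n$-th Taylor coefficients at $\mu=1$ are $O(2^n)$ and converge to $M_{\pm,n}(\zeta)$.

Now truncate \eqref{upm} to $|s|>\epsilon$ and expand in powers of $\int_0^1g(v-\theta s)d\theta$. Insert the Fourier representations of $g$ and $\omega$, and let $\epsilon\to0$. Since $\|g\|_{\cA_0}<\frac12$, dominated convergence gives the formula. \qed

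\subsection{Basic properties of the weights and the symbols}

\begin{proof}[Proof of Lemma \ref{weights}]
(a). The upper bound for $D$ and the bound $D\ge|\eta|t^{-2}$ are clear. We have $D\ge1$ for $|\eta|\le t/2$ and $D\ge1/(2t)$ otherwise, so $D\gtrsim1/t$. The Lipschitz constant of $D$ in $\eta$ is at most $t^{-2}+\pi t^{-1}\lesssim1/t$. Hence $D$ is temperate of order $1$, and the claims for $\rho,m,H$ follow.

Put $Q:=t\sin(\pi\xi)/\xi$. Then $|Q|\le2t$ and $|\pa_\eta Q|\le2\pi+4\le11$. In particular $|\Lambda|\le\log(1+4t)$. Let $d:=|\eta-\eta'|$, and let primes denote values at $\eta'$. Then
\begin{gather*}
|\arsinh Q-\arsinh Q'|\le2\arsinh\frac{|Q-Q'|}2\le2\log(1+11d),\\
|\cos\pi\xi-\cos\pi\xi'|\,|\arsinh Q'|\le\pi\min\Big\{1,\frac dt\Big\}\log(1+4t)\le\pi\log(1+4d).
\end{gather*}
The last step uses the concavity of the logarithm. So $|\Lambda-\Lambda'|\le6\log(1+d)+C$.

(b). The bounds $H\lesssim t$ and $m\lesssim1$ follow from the lower bound for $D$. The bound $\lr\eta m/t\le\rho$ follows from the definitions. Next,
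\[
D\min\{t^{-1},\lr\eta t^{-2}\}\le\lr\eta t^{-2}+|\eta|t^{-3},
\]
so $m\lesssim\rho/D$. Therefore $mH=m+\lr\eta m/(tD)\lesssim\rho/D$.

(c). Since $|\pa_t\xi|\le|\eta|t^{-2}$, we have $|\pa_tD|\le2|\eta|t^{-3}+\pi|\eta|t^{-2}$. Thus $|\pa_t\log D|\lesssim\rho$. Also
\[
|\pa_t\log H|\le\frac{\lr\eta}{t^2D}+|\pa_t\log D|\lesssim\rho .
\]

(d). Put $L:=t^2/|\eta|\le2t$. Then
\[
Q=L\sin\pi\xi,\qquad\sqrt{1+Q^2}=LD,\qquad\pa_t\xi=-\frac1L,\qquad\pa_tQ=\frac{2Q}t-\pi\cos\pi\xi .
\]
Consequently
\[
\pa_t\Lambda=\frac{\pi\cos^2\pi\xi}{LD}-\frac\pi L\sin(\pi\xi)\arsinh Q-\frac2t\,\frac{Q\cos\pi\xi}{\sqrt{1+Q^2}} .
\]
We conclude by using $\sin^2\pi\xi\le D$, $|\arsinh Q|\le\log(1+4t)$ and $2/t\le4/L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{symbols}]
We have $t/\sqrt2\le\sqrt{1+t^2}-\frac12\le|\lambda_\pm|\lesssim t$. Put $w_\pm:=\pi\zeta/\lambda_\pm$.

\noindent$\bullet$ {\it Case 1: $|\zeta|\le t/2$.} Here $D\sim1$ and $|w_\pm|\le\pi/\sqrt2$. Write $\cot w-1/w=w\Psi(w^2)$, with $\Psi$ holomorphic in the disc of radius $\pi^2$. Then
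\[
M_\pm=-i\pi^2\zeta\lambda_\pm^{-2}\,\Psi(\pi^2\zeta^2\lambda_\pm^{-2}).
\]
Hence $|M_\pm|\lesssim|\zeta|t^{-2}$ and $|M_+-M_-|\lesssim|\zeta||\lambda_+^{-2}-\lambda_-^{-2}|\lesssim|\zeta|t^{-3}$, as claimed.

\noindent$\bullet$ {\it Case 2: $|\zeta|>t/2$.} Since $\operatorname{Re}\mu\ge\frac12$, we have $|\operatorname{Im}w_\pm|\gtrsim|\zeta|t^{-2}$. Also $|w_\pm-\pi\zeta/t|\lesssim|\zeta|t^{-2}$. From
\[
|\sin w|^2=\sin^2\operatorname{Re}w+\sinh^2\operatorname{Im}w
\]
we deduce that $|\sin w_\pm|\gtrsim D$. As $|\cot w|\le1+|\sin w|^{-1}$, this gives $|M_\pm|\lesssim t^{-1}(1+1/D)\lesssim m$.

It remains to estimate the difference. If $|\zeta|\ge t^2$, then $D\sim|\zeta|t^{-2}$, and $|M_\pm|\lesssim t^{-1}\lesssim\rho/(tD)$. If $|\zeta|\le t^2$, then $D\lesssim1$ and $|w_+-w_-|\lesssim|\zeta|t^{-2}\le1$. Using
\[
\cot w_+-\cot w_-=\frac{\sin(w_--w_+)}{\sin w_+\sin w_-},
\]
we obtain
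\[
|M_+-M_-|\lesssim\frac1{t^2}\Big(1+\frac1D\Big)+\frac{|\zeta|}{t^3D^2}\lesssim\frac\rho{tD}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} J. Bedrossian and N. Masmoudi, {\it Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. Inst. Hautes \'Etudes Sci. 122 (2015), 195--300.

\bibitem{CO1} R. E. Caflisch and O. F. Orellana, {\it Long time existence for a slightly perturbed vortex sheet}, Comm. Pure Appl. Math. 39 (1986), 807--838.

\bibitem{CO2} R. E. Caflisch and O. F. Orellana, {\it Singular solutions and ill-posedness for the evolution of vortex sheets}, SIAM J. Math. Anal. 20 (1989), 293--307.

\bibitem{Cai} Y. Cai, {\it Global nonlinear stability of the plasma-vacuum free boundary problem for the 2D ideal incompressible MHD}, arXiv:2609.10009.

\bibitem{CKO1} T. Cie\'slak, P. Kokocki and W. S. O\.za\'nski, {\it Well-posedness of logarithmic spiral vortex sheets}, J. Differential Equations (2024).

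\bibitem{CKO2} T. Cie\'slak, P. Kokocki and W. S. O\.za\'nski, {\it Linear instability of symmetric logarithmic spiral vortex sheets}, J. Math. Fluid Mech. (2024).

\bibitem{De} J.-M. Delort, {\it Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. 4 (1991), 553--586.

\bibitem{DM} Y. Deng and N. Masmoudi, {\it Long-time instability of the Couette flow in low Gevrey spaces}, Comm. Pure Appl. Math. 76 (2023), 2804--2887.

\bibitem{DR} J. Duchon and R. Robert, {\it Global vortex sheet solutions of Euler equations in the plane}, J. Differential Equations 73 (1988), 215--224.

\bibitem{HL} L.-B. He and W.-W. Li, {\it Global stability and scattering theory for non-cutoff Boltzmann equation with soft potentials in the whole space: weak collision regime}, arXiv preprint, September 2023.

\bibitem{IJ1} A. D. Ionescu and H. Jia, {\it Axi-symmetrization near point vortex solutions for the 2D Euler equation}, Comm. Pure Appl. Math. 75 (2022), 818--891.

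\bibitem{IJ2} A. D. Ionescu and H. Jia, {\it Non-linear inviscid damping near monotonic shear flows}, Acta Math. 230 (2023), 321--399.

\bibitem{Le} G. Lebeau, {\it R\'egularit\'e du probl\`eme de Kelvin--Helmholtz pour l'\'equation d'Euler 2d}, ESAIM Control Optim. Calc. Var. 8 (2002), 801--825.

\bibitem{MZ} N. Masmoudi and W. Zhao, {\it Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. 199 (2024), 1093--1175.

\bibitem{Mo76} D. W. Moore, {\it The stability of an evolving two-dimensional vortex sheet}, Mathematika 23 (1976), 35--44.

\bibitem{Mo79} D. W. Moore, {\it The spontaneous appearance of a singularity in the shape of an evolving vortex sheet}, Proc. Roy. Soc. London Ser. A 365 (1979), 105--119.

\bibitem{MG} D. W. Moore and R. Griffith-Jones, {\it The stability of an expanding circular vortex sheet}, Mathematika 21 (1974), 128--133.

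\bibitem{Sa} P. G. Saffman, {\it Vortex Dynamics}, Cambridge University Press, 1992.

\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, {\it Self-similar algebraic spiral vortex sheets of 2-D incompressible Euler equations}, arXiv preprint, 2025.

\bibitem{SSBF} C. Sulem, P.-L. Sulem, C. Bardos and U. Frisch, {\it Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability}, Comm. Math. Phys. 80 (1981), 485--516.

\bibitem{Wu} S. Wu, {\it Mathematical analysis of vortex sheets}, Comm. Pure Appl. Math. 59 (2006), 1065--1206.

\end{thebibliography}

\end{document}
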